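\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title{Measurable webs and cocycles over rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all measurable invariant sub-bundles of a rational cocycle over a rational map of large topological degree, in any dimension: they are built from rational sub-bundles and the Oseledets filtration. On surfaces, invariant measurable webs are therefore rational, apart from the slow direction. For surface automorphisms of positive entropy, we prove that an invariant line field which is holomorphic along stable and unstable manifolds is rational. In particular, the stable direction is locally tangent to a holomorphic foliation only for Kummer examples.
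\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Favre and Pereira \cite{FP1,FP2} classified the rational surface maps that preserve a foliation or a web, following the work of Cantat and Favre \cite{CF} on birational maps. In these results the invariant object is algebraic from the start. The objects that dynamics produces are seldom of this kind. They come from Oseledets' theorem or from a linearization, and they are defined only almost everywhere or on a small open set.

Here we determine when such an object is algebraic. For maps of large topological degree we obtain a complete answer, in every dimension and for every rational cocycle. For automorphisms of surfaces we obtain a criterion, which characterizes Kummer examples by a local property of their stable manifolds.

\subsection{Terminology}
Let $X$ be a smooth complex projective variety of dimension $d$. Let $f:X\dto X$ be a dominant rational map with dynamical degrees $\la_1,\dots,\la_d$, so that $\la_d$ is the topological degree. We consider two classes of maps.
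\begin{enumerate}
\item[(L)] $f$ has \emph{large topological degree}, that is $\la_d>\la_{d-1}$. This includes all non-invertible endomorphisms of $\PP^d$.
\item[(A)] $d=2$ and $f$ is an automorphism with $\la:=\la_1>1$.
\end{enumerate}
In both cases $f$ has a canonical mixing measure of maximal entropy $\mu$. Measurable objects are considered up to $\mu$-null sets.

A \emph{rational cocycle} is a matrix $A\in\GL_r(\C(X))$. We put $A^{(n)}(x)=A(f^{n-1}x)\cdots A(x)$. The action of $f$ on any bundle of tensors or of jets of functions is of this form in a rational frame. A \emph{measurable sub-bundle} is a measurable map $W$ from $X$ to a Grassmannian of $\C^r$. It is \emph{invariant} if $A(x)W(x)=W(fx)$, and \emph{rational} if it agrees almost everywhere with a rational map. Each invariant line field has a Lyapunov exponent. The \emph{Oseledets filtration} is formed by the invariant sub-bundles
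\[
E^{\le\chi}(x)=\Big\{v\in\C^r \ :\ \limsup_{n\to+\infty}\tfrac1n\log\|A^{(n)}(x)v\|\le\chi\Big\}.
\]
A \emph{measurable $k$-web} on a surface assigns $k$ distinct tangent directions to almost every point. It is \emph{rational} if it agrees almost everywhere with a singular holomorphic $k$-web on $X$.

\subsection{Main results}
The Oseledets filtration is in general not rational. Our first theorem says that in case (L) it is the only source of non-rational invariants.

\begin{THM}\label{TI:A}
Let $f$ have large topological degree, and let $\ell$ be a measurable invariant line field of a rational cocycle, with exponent $\chi$. Then there is a rational invariant sub-bundle $V$ such that $\ell=V\cap E^{\le\chi}$. In particular, $\ell$ is rational if $\chi$ is the largest exponent of the cocycle.
\end{THM}

Taking exterior powers, the theorem describes invariant sub-bundles of any rank in any tensor construction. It can be restated in terms of groups. The Galois group $G$ of the cocycle is the stabilizer of all rational invariant sub-bundles of all tensor constructions. Zimmer's complex algebraic hull is the stabilizer of all measurable ones. By Theorem~\ref{TI:A}, \emph{the hull is the stabilizer in $G$ of the Oseledets filtration}.

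On a surface whose two exponents differ, call \emph{slow direction} the line in the Oseledets filtration of the tangent bundle. The classification of \cite{FP1,FP2} now applies without any regularity assumption.

\begin{COR}\label{CI:B}
Let $f$ be a rational surface map with $\la_2>\la_1$, and let $\cW$ be an invariant measurable $k$-web.
\begin{enumerate}
\item If the two exponents of $\mu$ are equal, then $\cW$ is rational.
\item Otherwise $k\le2$, and $\cW$ consists of the slow direction, a rational foliation, or both.
\end{enumerate}
Thus if $k=2$, then $f$ preserves a singular holomorphic foliation or $2$-web. If $k\ge3$, then $f$ is Latt\`es-like in the sense of \cite{FP2}.
\end{COR}

Theorem~\ref{TI:A} rests on the following analogue of Chow's theorem. We write $F(x,v)=(f(x),A(x)v)$ for the map induced on $Y=X\times\PP^{r-1}$.

\begin{THM}\label{TI:C}
Let $f$ have large topological degree, and let $A$ be a rational cocycle. Let $s:U\to\PP^{r-1}$ be holomorphic on a connected open set $U\subset X$. Let $R_n$ be the set of points of $U\cap f^{-n}(U)$ near which $A^{(n)}s=s\circ f^n$. If $\limsup\mu(R_n)>0$, then the graph of $s$ is contained in an $F$-periodic irreducible subvariety of $Y$ of dimension $d$.
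\end{THM}

For automorphisms there is no open set to work on, since stable and unstable manifolds may form only Cantor families of curves. The substitute is a theorem of Hartogs type. Holomorphy along these manifolds is understood almost everywhere for the conditional measures of $\mu$, see \S\ref{S:plaques}.

\begin{THM}\label{TI:D}
Let $f$ be an automorphism of a projective surface with positive entropy, and let $\ell$ be a measurable invariant line field of a rational cocycle. If $\ell$ is holomorphic along stable and along unstable manifolds, then $\ell$ is rational. This hypothesis always holds when the cocycle has a single Lyapunov exponent.
\end{THM}

Recall that $(X,f)$ is a \emph{Kummer example} if it is obtained from an affine automorphism of a torus by taking a finite quotient and a birational model \cite{CDp}.

\begin{COR}\label{CI:E}
For an automorphism $f$ of a projective surface with positive entropy, the following are equivalent.
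\begin{enumerate}
\item $(X,f)$ is a Kummer example.
\item On some open set of positive measure, the stable direction is almost everywhere tangent to a holomorphic foliation.
\item The stable direction is holomorphic along unstable manifolds.
\end{enumerate}
\end{COR}

Finally we obtain an algebraic form of Liv\v sic's regularity theorem.

\begin{COR}\label{CI:F}
Let $f$ be of class \textup{(L)} or \textup{(A)}. Every measurable conjugacy between two rational cocycles, each with a single exponent, is rational. If $\varphi\in\C(X)$, every measurable solution of $u\circ f-u=\varphi$ is rational.
\end{COR}

Let us compare these statements with earlier work. Upgrading a measurable invariant to an algebraic one is the heart of Zdunik's characterization of Latt\`es maps \cite{Zd}, and of the Kummer rigidity theorem of Cantat and Dupont \cite{CDp}. The latter algebraizes the stable lamination when $\mu$ is absolutely continuous. Corollary~\ref{CI:E} needs no assumption on $\mu$. It settles for compact surfaces the analogue of a question on H\'enon maps that is discussed, and partly answered, by Cantat and Dujardin \cite{CDj}. Tapiero \cite{Ta} studied the extension of certain local invariant foliations on $\PP^2$. Ji and Xie \cite{JX} algebraized local symmetries in dimension one. Over uniformly or partially hyperbolic smooth systems, measurable invariants are known to be continuous under various hypotheses \cite{KS,Bu}. The model for Theorem~\ref{TI:A} is the computation by Eskin, Filip and Wright of the hull of the Kontsevich--Zorich cocycle \cite{EFW}.

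Two problems are left open. We do not determine the hull of a cocycle with several exponents over an automorphism. We also say nothing about maps outside the classes (L) and (A).

\subsection{Outline of the paper}
Section~\ref{S:basics} collects the facts we use about $\mu$. Section~\ref{S:holo} passes from measurability to holomorphy along unstable manifolds, by the known method of holonomies and Ledrappier's invariance principle \cite{Le,AV}. The main new step is the passage from holomorphy to algebraicity. In Section~\ref{S:thmC} it is done by a zero estimate, in the manner of transcendence theory. Theorem~\ref{TI:A} follows in Section~\ref{S:thmA}. Section~\ref{S:thmD} treats automorphisms, by an interpolation argument inspired by the polynomial method in incidence geometry \cite{GK}. Section~\ref{S:exam} contains examples.

\section{Basics on the measure of maximal entropy}\label{S:basics}

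Fix a very ample line bundle $L$ on $X$ with positive curvature form $\om$. On $Y$ we use $H=L\boxtimes\mathcal O(1)$, with curvature $\om_Y=\om+\om_{\FS}$. The letter $C$ denotes constants that may change from line to line.

\subsection{The measure}
In case (L), $\mu$ is the limit of $\la_d^{-n}(f^n)^*\Theta$ for any smooth probability measure $\Theta$. It is mixing, it satisfies $f^*\mu=\la_d\mu$, and all its exponents are positive \cite{Gu,DNT}. By the definition of $\la_{d-1}$, there is $\delta<\la_d$ with
\begin{equation}\label{E:deg}
\int_X\om\wedge(f^n)^*\om^{d-1}\le C\delta^n .
\end{equation}
In case (A), $\mu=T^+\wedge T^-$, where $T^\pm$ are closed positive currents with continuous potentials and $f^*T^\pm=\la^{\pm1}T^\pm$. This measure is mixing and hyperbolic, and it is the unique measure of maximal entropy \cite{C1,C2}.

In both cases quasi-psh functions are $\mu$-integrable. Hence $\mu$ does not charge locally pluripolar sets \cite{GZ}, such as proper analytic subsets of a ball.

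Write $A=\tilde A/b$, where $b$ and the entries of $\tilde A$ are sections of some power $L^q$. Let $\Sigma$ be a proper algebraic set containing the indeterminacy and critical sets of $f$ and the zeros of $b\det\tilde A$. In case (A) we also include the corresponding set for the inverse cocycle $(A\circ f^{-1})^{-1}$ over $f^{-1}$. The function $\log\dist(\cdot,\Sigma)$ is integrable. The norms of $A^{\pm1}$, $\tilde A^{\pm1}$ and $DA$ are bounded by a negative power of $\dist(\cdot,\Sigma)$. In particular Oseledets' theorem applies to $A$.

\begin{lemma}\label{L:cover}
Let $\pi:Z\to X$ be a generically finite surjective morphism from an irreducible projective variety. Let $g:Z\dto Z$ satisfy $\pi\circ g=f^n\circ\pi$ for some $n\ge1$. Then $\mu_Z=\pi^*\mu/\deg\pi$ is $g$-invariant and ergodic.
\end{lemma}
\begin{proof}
The maps $g$ and $f^n$ have the same dynamical degrees \cite{DN}. In case (L), desingularize $Z$. Pulling back $\pi^*\Theta$ by the iterates of $g$ shows that $\mu_Z$ is the canonical measure of $g$. In case (A), $g$ is an automorphism of the normalization of $X$ in $\C(Z)$, and hence of its minimal resolution. The measure $\mu_Z$ is invariant and has entropy at least $n\log\la$. So it is the measure of maximal entropy of $g$.
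\end{proof}

\subsection{Unstable plaques}\label{S:plaques}
Let $(\hat X,\hat f,\hat\mu)$ be the natural extension, whose points are the backward orbits $\hat x=(x_{-n})_{n\ge0}$. In case (A) it is $X$ itself. Put $p=d$ in case (L) and $p=1$ in case (A).

A \emph{plaque} is a sequence $g=(g_n)_{n\ge0}$ of holomorphic maps from a ball $B\subset\C^p$ to $X\setminus\Sigma$, such that $g_0$ is an embedding and $f\circ g_{n+1}=g_n$. We identify it with the set of points $g(y)=(g_n(y))_n$ of $\hat X$. There is $\kappa>0$ such that almost every $\hat x$ lies in a plaque satisfying
\begin{equation}\label{E:plaque}
\begin{gathered}
\mathrm{diam}\,g_n(B)\le Ce^{-\kappa n},\qquad \dist(g_n(B),\Sigma)\ge C^{-1}e^{-n},\\
\|A(g_ny)^{-1}A(g_nz)-I\|+\|A(g_ny)A(g_nz)^{-1}-I\|\le Ce^{-\kappa n}
\end{gathered}
\end{equation}
for all $n$ and all $y,z\in B$, where $C$ depends on $\hat x$. The first estimate is Pesin's unstable manifold theorem in case (A). In case (L) it is the construction of inverse branches of \cite{BD}; see \cite{DD} for rational maps. The other two follow after decreasing $\kappa$ and $B$, because $\dist(x_{-n},\Sigma)$ decays subexponentially by Birkhoff's theorem. Plaques are open pieces of unstable manifolds.

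A \emph{box} is a set $Q\subset\hat X$ of positive measure which is a disjoint union of plaques satisfying \eqref{E:plaque} with the same constant. We require these plaques to be graphs over the same ball $B$, for the first $p$ coordinates of a chart of $X$. Countably many arbitrarily small boxes cover a set of full measure.

In case (L), $B$ is a ball in $X$ and the $g_n$ are inverse branches of $f^n$. Since $f^*\mu=\la_d\mu$, we have $\mu(g_n(K))=\la_d^{-n}\mu(K)$ for $K\subset B$. So the conditional measures of $\hat\mu$ on the plaques of a box are proportional to $\mu|_B$.

A measurable map on $\hat X$ is \emph{holomorphic along unstable manifolds} if almost every point has a neighborhood in its plaque on which the map agrees with a holomorphic map, almost everywhere for the conditional measure. In case (A), stable plaques and holomorphy along stable manifolds are defined using $f^{-1}$.

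\subsection{Product structure}\label{S:product}
In case (A) the measure $\mu$ has a local product structure \cite{BLS,C1,C2}. Write $\D_\rho$ for the disk of radius $\rho$, and $\D=\D_1$. A \emph{rectangle} consists of local coordinates $(z,w)$, a family $\cU$ of disjoint unstable plaques that are graphs over $\{z\in\D_2\}$, and a family $\cS$ of disjoint stable plaques that are graphs over $\{w\in\D_2\}$. Both families satisfy \eqref{E:plaque} uniformly, and the following properties hold.
\begin{enumerate}
\item[(P1)] Each $W\in\cU$ meets each $S\in\cS$ in exactly one point, where $|z|,|w|<1/10$. The set $\Pi\simeq\cU\times\cS$ of these points has positive measure.
\item[(P2)] The probability measure $\mu|_\Pi/\mu(\Pi)$ is a product $\nu^u\times\nu^s$. The measure $m_W$ induced by $\nu^s$ on $W\in\cU$ is the restriction to $\Pi$ of the slice $cT^+|_W$, with $c$ independent of $W$. The symmetric statement holds for the measures $m_S$ and $T^-$.
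\end{enumerate}
Countably many arbitrarily small rectangles cover a set of full measure. One may replace $\cU$ and $\cS$ by subfamilies of positive measure. Since $T^\pm$ have bounded local potentials, (P2) gives
\begin{equation}\label{E:pot}
\int\log\frac1{|z-z'|}\,dm_W(z')\le C\qquad(z\in\D,\ W\in\cU),
\end{equation}
and likewise for $m_S$. In particular these measures have no atoms.

\subsection{The invariance principle}
We use the following case of a theorem of Ledrappier \cite{Le}; see also \cite{AV}.

\begin{thm}\label{T:Le}
Let $\Phi$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\cB$ be a $\sigma$-algebra with $\Phi^{-1}\cB\subset\cB$ whose images under the iterates of $\Phi$ generate. Let $M$ be a $\cB$-measurable matrix cocycle with $\log\|M^{\pm1}\|$ integrable and a single Lyapunov exponent. Then every measurable $M$-invariant line field is $\cB$-measurable modulo null sets.
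\end{thm}

\section{Holomorphy along unstable manifolds}\label{S:holo}

In this section $f$ is of class (L) or (A).

\begin{prop}\label{P:holo}
Let $\ell$ be a measurable invariant line field on $\hat X$ whose exponent is the largest exponent $\chi$ of $A$. Then $\ell$ is holomorphic along unstable manifolds.
\end{prop}
\begin{proof}
Let $E(\hat x)$ be the Oseledets space of $\chi$. It contains $\ell(\hat x)$. At an Oseledets regular point, the backward orbit of a non-zero vector of $E$ has exponential rate $-\chi$. The backward orbit of any other non-zero vector has rate at least $-\chi+\gamma$, for a fixed $\gamma>0$. Fix $0<\eps<\min(\gamma,\kappa/4)$. Almost every $\hat x$ satisfies, for some $C$ and all $0\le j\le n$,
\begin{equation}\label{E:osel}
\|A^{(n-j)}(x_{-n})\|\le Ce^{(n-j)\chi+\eps n},\qquad
\|A^{(n)}(x_{-n})^{-1}|_{E(\hat x)}\|\le Ce^{-n\chi+\eps n}.
\end{equation}
Take a box $Q$ in which each plaque $g$ has a measurably chosen regular point $g(y_g)$ satisfying \eqref{E:osel} with a uniform constant. We may assume that the plaques extend, with the same estimates, to a fixed ball, and that $B$ is as small as we wish. Countably many such boxes cover a set of full measure. Write $A_{j,n}(y)=A^{(n-j)}(g_ny)$ and $A_n=A_{0,n}$.

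\smallskip
\emph{Step 1: a holomorphic frame of $E$.} Consider the norms
\[
|v|_n=\max_{0\le j\le n}e^{-(n-j)\chi}\|A_{j,n}(y_g)v\|.
\]
They satisfy $\|v\|\le|v|_n\le Ce^{\eps n}\|v\|$ and $|A(g_ny_g)v|_{n-1}\le e^\chi|v|_n$. By \eqref{E:plaque},
\[
|A(g_ny)v|_{n-1}\le e^\chi\big(1+Ce^{(\eps-\kappa)n}\big)|v|_n
\]
for all $y$. Hence $\|A_{j,n}(y)\|\le Ce^{(n-j)\chi+\eps n}$ for all $y$.

For a unit vector $v\in E_g:=E(g(y_g))$, put $v_n=A_n(y_g)^{-1}v$. Then
\[
A_{j,n+1}(y)v_{n+1}-A_{j,n}(y)v_n=A_{j,n}(y)\big[A(g_{n+1}y)A(g_{n+1}y_g)^{-1}-I\big]v_n
\]
has norm at most $Ce^{-j\chi}e^{-\kappa n/2}$. Taking $j=0$, we see that $h_g(y)v=\lim A_n(y)v_n$ exists. It is holomorphic in $y$, uniformly bounded, and equal to $v$ at $y_g$. Summing over $n\ge j$ gives
\begin{equation}\label{E:shadow}
\|A_j(y)^{-1}h_g(y)v-v_j\|\le Ce^{-j(\chi+\kappa/2)} .
\end{equation}
So the backward orbit of $h_g(y)v$ has rate at most $-\chi+\eps$. Therefore $h_g(y)v\in E(g(y))$ whenever $g(y)$ is regular. By Cauchy's estimates, $\|h_g(y)v-v\|\le1/2$ if $B$ is small. Thus $h_g(y)$ maps an orthonormal basis of $E_g$, chosen measurably in $g$, to a frame of $E$ of bounded distortion.

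Let $g(y)$ and $g(z)$ be regular points of the same plaque. Two vectors $u\in E(g(y))$ and $u'\in E(g(z))$ have the same coordinates in this frame if and only if
\begin{equation}\label{E:same}
\|A_j(y)^{-1}u-A_j(z)^{-1}u'\|=O(e^{-j(\chi+\kappa/2)}).
\end{equation}
One implication is \eqref{E:shadow}. The other follows from it, since no non-zero vector has a backward orbit of rate less than $-\chi$.

\smallskip
\emph{Step 2: the invariance principle.} Let $\Phi$ be the first return map of $\hat f^{-1}$ to $Q$, with return time $\tau$. Let $M(\hat y)$ be the matrix in our frame of the restriction of $A^{(\tau)}(y_{-\tau})^{-1}$ to $E(\hat y)$. This cocycle has a single exponent, and $\log\|M^{\pm1}\|$ is integrable by Kac's formula.

Let $\cB$ be the $\sigma$-algebra generated by the return times $\tau(\Phi^j\hat y)$ and the plaques containing $\Phi^j\hat y$, for $j\ge0$. Condition \eqref{E:same} is stable under a shift of the index $j$. Hence $M$ takes the same value at two points in the same atom of $\cB$, so $M$ is $\cB$-measurable. Suppose that $\Phi^{-n}\hat y$ and $\Phi^{-n}\hat z$ lie in the same atom for all $n$. Then $\hat f^N\hat y$ and $\hat f^N\hat z$ lie in a common plaque for arbitrarily large $N$, and $\hat y=\hat z$ by \eqref{E:plaque}. So Theorem~\ref{T:Le} applies. Outside a null set, the coordinates of $\ell$ are constant on the atoms of $\cB$.

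\smallskip
\emph{Step 3: the atoms.} We argue as in \cite{LS}. Let $\Gamma\subset X$ be the part of the chart lying over $\partial B$. For Lebesgue almost every choice of the radius of $B$, the $\mu$-measures of the $e^{-\kappa n/2}$-neighborhoods of $\Gamma$ are summable. By the Borel--Cantelli lemma and \eqref{E:plaque}, almost every $\hat y\in Q$ has a connected neighborhood $N$ in its plaque whose backward images all avoid $\Gamma$. The plaques of $Q$ are open pieces of unstable manifolds with boundary over $\Gamma$. So each $\hat f^{-n}(N)$ is either contained in one plaque of $Q$ or disjoint from $Q$. Hence $N$ lies in one atom of $\cB$. On $N$, the line $\ell$ is almost everywhere spanned by $h_g(y)v$ for a fixed vector $v$.
\end{proof}

\section{Local invariants are algebraic}\label{S:thmC}

In this section we prove Theorem~\ref{TI:C}. Write $\tilde s(x)=(x,s(x))$.

\subsection{Many invariant branches}

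\begin{lemma}\label{L:branches}
There are a ball $B\Subset U$, an open set $U'\Subset U$ and constants $c,C>0$ with the following property. For infinitely many $n$, there are at least $c\la_d^n$ inverse branches $g_n:B\to U'$ of $f^n$ such that $F^n\circ\tilde s\circ g_n=\tilde s$ and $\dist(f^jg_n(B),\Sigma)\ge C^{-1}e^{-n}$ for $0\le j\le n$.
\end{lemma}
\begin{proof}
Choose a compact set $K\subset U$ of nearly full measure in $U$. For infinitely many $n$, the sets $\{\hat x: x_0\in K,\ x_{-n}\in R_n\cap K\}$ have measure bounded from below. Finitely many small boxes cover $\hat X$ up to a set of arbitrarily small measure. So one box, over a ball $B\Subset U$, meets infinitely many of these sets in measure at least some $c>0$.

Let $g$ be a plaque of this box meeting the $n$-th set. For large $n$, \eqref{E:plaque} shows that $g_n(B)$ lies in a fixed neighborhood $U'\Subset U$ of $K$. The identity $F^n\circ\tilde s\circ g_n=\tilde s$ holds near one point, hence on $B$. The plaques with a given $n$-th term have total measure at most $\la_d^{-n}$, and the lemma follows.
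\end{proof}

\subsection{A zero estimate}

\begin{prop}\label{P:zero}
There is a constant $C$ such that, for all $N\ge1$ and all $P\in H^0(Y,H^N)$ with $P\circ\tilde s\not\equiv0$, the section $P\circ\tilde s$ vanishes to order at most $CN$ at the center of $B$.
\end{prop}
\begin{proof}
Normalize $P$ so that $\|P\|\le1$. For $t>0$ put
\[
\psi=\frac1{2N}\log\big(\|P\|^2+e^{-2Nt}\big),\qquad \Theta=\om_Y+dd^c\psi .
\]
Then $\Theta$ is smooth and semi-positive, and $-t\le\psi\le1$. As $t\to\infty$, the forms $\tilde s^*\Theta$ converge to $1/N$ times the current of integration on the divisor of $P\circ\tilde s$. By Lelong's inequality, it is enough to bound
\[
I=\int_B\tilde s^*\Theta\wedge\om^{d-1}
\]
independently of $N$, $P$ and $t$.

Fix $n$ as in Lemma~\ref{L:branches}, and let $G\subset U'$ be the union of the disjoint sets $g_n(B)$. Let $a$ be the rational map to the projective space of matrices defined by $A$. We compute on a smooth model of $X$ on which the maps $f^j$ and $a\circ f^j$ are morphisms for $j\le n$. Put
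\[
\Omega=(f^n)^*\om^{d-1},\qquad \alpha_j=(a\circ f^j)^*\om_{\FS},\qquad
\beta=(f^n)^*\om+\sum_{j<n}\alpha_j+s^*\om_{\FS}.
\]
These forms are smooth, closed and semi-positive, the last one over $U$. Let $A_j$ and $\sigma$ be local non-vanishing holomorphic lifts of $a\circ f^j$ and $s$. Using Hilbert--Schmidt norms, define over $U$
\[
v=\log\frac{\|A_{n-1}\cdots A_0\,\sigma\|}{\|A_{n-1}\|\cdots\|A_0\|\,\|\sigma\|}+\psi\circ F^n\circ\tilde s .
\]
Then $v\le1$, and $v$ is $\beta$-psh. Indeed, let $\rho$ be a local potential of $\om$ and put $\xi=A_{n-1}\cdots A_0\sigma$. Adding a local potential of $\beta$ to $v$ gives the psh function
\[
\frac1{2N}\log\Big(|P(f^n,\xi)|^2+e^{-2Nt}e^{2N\rho\circ f^n}\|\xi\|^{2N}\Big).
\]
On $G$ we have $\beta+dd^cv=(F^n\circ\tilde s)^*\Theta$. We also have $v\ge-C_0n^2-t$ there, by the lower bound on the distance to $\Sigma$. So $v'=\max(v,-C_0n^2-t-1)$ is a bounded $\beta$-psh function which equals $v$ on $G$.

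Let $\zeta$ be a cutoff function with compact support in $U$, equal to $1$ on $U'$. Each branch contributes exactly $I$ to the integral of $(F^n\circ\tilde s)^*\Theta\wedge\Omega$ over $G$. Hence
\begin{equation}\label{E:main}
c\la_d^n\,I\le\int\zeta\,(\beta+dd^cv')\wedge\Omega=\int\zeta\,\beta\wedge\Omega+\int v'\,dd^c\zeta\wedge\Omega .
\end{equation}
By \eqref{E:deg}, the last integral is at most $C(n^2+t)\delta^n$. In the first integral on the right, $(f^n)^*\om$ contributes at most $C\la_d^n$, and $s^*\om_{\FS}$ contributes at most $C\delta^n$. Since $a$ is defined by sections of $L^q$,
\[
\int\alpha_j\wedge\Omega=\la_d^j\int a^*\om_{\FS}\wedge(f^{n-j})^*\om^{d-1}
\le q\la_d^j\int\om\wedge(f^{n-j})^*\om^{d-1}\le C\la_d^j\delta^{n-j}.
\]
The sum over $j$ is at most $C\la_d^n$. Divide \eqref{E:main} by $\la_d^n$ and let $n\to\infty$. This gives $I\le C/c$.
\end{proof}

\subsection{Proof of Theorem~\ref{TI:C}}
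Let $Z$ be the Zariski closure of the graph of $s$. It is irreducible because $U$ is connected. By Proposition~\ref{P:zero}, the restriction to $Z$ of a section of $H^N$ is determined by a jet of order $CN$ in $d$ variables. So these restrictions form a space of dimension $O(N^d)$, and $\dim Z=d$. For some $n$, the map $F^n$ sends an open piece of the graph onto another one. Hence $F^n(Z)=Z$. \qed

\section{Maps of large topological degree}\label{S:thmA}

In this section we prove Theorem~\ref{TI:A} and Corollary~\ref{CI:B}.

\subsection{The rational span of a line field}
Let $\ell$ be a measurable invariant line field on $X$. Let $V$ be a rational sub-bundle of least rank containing $\ell$ almost everywhere. It is unique, since the intersection of two such bundles is another one. It is invariant, since $A^{-1}(V\circ f)$ has the same property.

\begin{lemma}\label{L:span}
If a holomorphic sub-bundle over a ball contains $\ell$ on a set of positive measure, then its rank is at least that of $V$.
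\end{lemma}
\begin{proof}
Among all such sub-bundles over all balls, choose one of least rank $m$. Call it $W$, let $U$ be its ball, and put $K=\{x\in U:\ell(x)\subset W(x)\}$.

Fix $n$. Consider a connected component of $(U\cap f^{-n}U)\setminus\bigcup_{j<n}f^{-j}\Sigma$ that meets $K\cap f^{-n}K$ in positive measure. On it, both $W$ and $W'=(A^{(n)})^{-1}(W\circ f^n)$ contain $\ell$ on this set of positive measure. Their intersection is a holomorphic sub-bundle outside a proper analytic subset, which is null. By minimality of $m$, we get $W=W'$ on the component.

So for the cocycle $\Lambda^mA$ and the section $s=\Lambda^mW$, the set $R_n$ contains almost all of $K\cap f^{-n}K$. By mixing, $\liminf\mu(R_n)\ge\mu(K)^2$. By Theorem~\ref{TI:C}, the graph of $W$ lies in a periodic irreducible subvariety $Z\subset X\times\mathrm{Gr}(m,r)$ that is generically finite over $X$.

The set of pairs $(x,W'')\in Z$ with $\ell(x)\subset W''$ is invariant under the return map of $Z$, and it has positive measure for $\mu_Z$. By Lemma~\ref{L:cover} it has full measure. So $\ell$ lies almost everywhere in the intersection of all the subspaces $W''$ with $(x,W'')\in Z$. This intersection is a rational sub-bundle of rank at most $m$.
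\end{proof}

\subsection{Proof of Theorem~\ref{TI:A}}
In a rational frame of $V$, the restriction of $A$ to $V$ is a rational cocycle. The change of frame has log-integrable distortion, so it does not affect the exponents. We may therefore assume that $V=\C^r$.

On $\hat X$, let $E^{>\chi}$ be the sum of the Oseledets spaces with exponent greater than $\chi$. Put $W=\ell\oplus E^{>\chi}$, and let $m$ be its rank. The exponent of the line $\Lambda^mW$ is the sum of the $m$ largest exponents of $A$. This is the largest exponent of $\Lambda^mA$. By Proposition~\ref{P:holo}, $\Lambda^mW$ is holomorphic along unstable manifolds.

The conditional measures on plaques are proportional to $\mu$. So there are a ball of positive measure and a plaque $g$ such that $y\mapsto\Lambda^mW(g(y))$ agrees $\mu$-almost everywhere on this ball with a holomorphic map. That map takes values in the Grassmannian, because $\mu$ does not charge proper analytic subsets. It thus defines a holomorphic sub-bundle of rank $m$ which contains $\ell(y)$ for almost every $y$ in the ball.

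Lemma~\ref{L:span} gives $m=r$. So $V=\ell\oplus E^{>\chi}$, which means that $\ell=V\cap E^{\le\chi}$. If $\chi$ is the largest exponent, then $\ell=V$. \qed

\subsection{Proof of Corollary~\ref{CI:B}}
The product of the $k$ directions of $\cW$ is an invariant line field in $\mathrm{Sym}^kTX$. If the two exponents are equal, this cocycle has a single exponent. The line field is then rational by Theorem~\ref{TI:A}, and it defines an invariant singular holomorphic $k$-web.

Suppose that the exponents differ. On $\hat X$ the tangent space is the sum of a slow and a fast line. Suppose that $\cW$ contains other directions, and take the largest modulus of their slopes with respect to the fast line. This is a positive measurable function tending to $0$ along almost every forward orbit, which contradicts Poincar\'e recurrence. So $\cW$ contains only slow and fast directions. The slow direction is a function on $X$. If $\cW$ contains the fast direction, then that direction is also a function on $X$, and it is rational by Theorem~\ref{TI:A}.

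The assertion for $k\ge3$ follows from (1) and \cite[Theorem~A]{FP2}. That theorem states that a rational surface map with $\max(\la_1,\la_2)>1$ preserving a singular holomorphic $k$-web, $k\ge3$, is Latt\`es-like. \qed

\section{Automorphisms of surfaces}\label{S:thmD}

In this section we prove Theorem~\ref{TI:D} and Corollaries~\ref{CI:E} and~\ref{CI:F}. The second assertion of Theorem~\ref{TI:D} is Proposition~\ref{P:holo} applied to $f$ and $f^{-1}$. From now on we assume that $\ell$ is holomorphic along stable and unstable manifolds.

\subsection{Reduction to a dimension count}
Put $\tilde\ell(x)=(x,\ell(x))$. The measure $\tilde\ell_*\mu$ on $Y$ is $F$-invariant and mixing. Let $Z\subset Y$ be an irreducible subvariety of least dimension having positive measure. Its proper subvarieties are null. By recurrence, $Z$ is periodic. By mixing, it has full measure and is invariant. It dominates $X$.

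\emph{It is enough to prove that $\dim Z=2$.} Indeed, $\tilde\ell_*\mu$ is then an invariant measure which is absolutely continuous with respect to $\mu_Z$. The two measures are equal by Lemma~\ref{L:cover}. So $Z\to X$ has degree one, and $\ell$ is rational.

Take a small rectangle as in \S\ref{S:product} and pass to subfamilies. We may then assume that for each $W\in\cU$ there is a holomorphic map $\sigma_W:\D_2\to Y$ lifting $W$ and equal to $\tilde\ell$ almost everywhere for $m_W$. We may assume the same for each $S\in\cS$. We may also assume that the derivatives of these maps are uniformly bounded on $\D_{3/2}$. They take values in $Z$, since $m_W$ and $m_S$ have no atoms.

The next three lemmas are stated for $\cU$. They hold for $\cS$ after replacing $f$ by $f^{-1}$.

\subsection{Growth along plaques}

\begin{lemma}\label{L:area}
For all $W\in\cU$ and $n\ge0$, we have $\int_\D(F^n\circ\sigma_W)^*\om_Y\le C\la^n$.
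\end{lemma}
\begin{proof}
The operator $(f^n)^*$ on $H^{1,1}(X)$ has norm $O(\la^n)$. By telescoping, $(f^n)^*\om=\theta_n+dd^cv_n$, where the form $\theta_n$ and the function $v_n$ are bounded by $C\la^n$. So the restriction of $(f^n)^*\om$ to $W$ has a potential bounded by $C\la^n$ on $\D_{3/2}$.

Let $s$ be a non-vanishing holomorphic lift of the second component of $\sigma_W$. The function
\[
\phi=\log\|\tilde A(f^{n-1}x)\cdots\tilde A(x)s\|-\log\|s\|\qquad(x\in W)
\]
is at most $Cn$. It is at least $-Cn^2$ at the points of $\Pi$, by \eqref{E:plaque} for stable plaques. Moreover
\[
dd^c\phi+q\sum_{j<n}(f^j)^*\om+s^*\om_{\FS}+(f^n)^*\om\ \ge\ (F^n\circ\sigma_W)^*\om_Y .
\]
The left-hand side is thus the Riesz measure of a subharmonic function which is at most $C\la^n$ on $\D_{3/2}$, and at least $-C\la^n$ at some point of $\D_{1/10}$. By Jensen's formula, its mass on $\D$ is at most $C\la^n$.
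\end{proof}

Call a function $\psi$ \emph{admissible} if it is smooth near $Z$ and $\om_Y+dd^c\psi\ge0$. It is essential that the constants below do not depend on $\psi$.

\begin{lemma}\label{L:energy}
There is a constant $C$ with the following property. Let $\psi$ be admissible, $a\in\mathbb R$ and $t>0$, and put $u=\max(-t,\min(t,\psi-a))$. Then
\[
\int_{\cU}\|\nabla(u\circ\sigma_W)\|^2_{L^2(\D)}\,d\nu^u(W)\le Ct .
\]
\end{lemma}
\begin{proof}
Up to a fixed factor, the integrand is the bounded function
\[
\cE(W)=\int_\D\sigma_W^*(du\wedge d^c\psi).
\]
Let $\zeta$ be a cutoff function with compact support in $\D$, equal to $1$ on $\D_{1/2}$. For $W_0\in\cU$, put $G=F^n\circ\sigma_{W_0}$ and
\[
J_n(W_0)=\int\zeta\,G^*(du\wedge d^c\psi)
=-\int\zeta\,(u\circ G)\,G^*dd^c\psi-\int(u\circ G)\,d\zeta\wedge G^*d^c\psi .
\]
We have $\pm dd^c\psi\le2\om_Y+dd^c\psi$. So by Lemma~\ref{L:area}, the first term on the right is at most
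\[
2t\int\zeta\,G^*\om_Y+t\int(\psi\circ G)\,dd^c\zeta\le Ct\la^n+O(1).
\]
The second term is $O(\la^{n/2})$ by the Cauchy--Schwarz inequality. The implied constants depend on $\psi$ and $t$, but not on $n$ or $W_0$. Hence $\la^{-n}J_n\le Ct+o(1)$ uniformly.

Let $n$ be large and let $W_0$ be typical. Consider the plaques $W\in\cU$ such that $f^{-n}(W\cap\Pi)$ has positive $m_{W_0}$-measure. By \eqref{E:plaque}, the disks $f^{-n}(W)$ are disjoint and lie in the part of $W_0$ over $\D_{1/2}$. On each of them $G=\sigma_W\circ f^n$, because this holds on a set of positive measure by the invariance of $\ell$. Therefore $\sum_W\cE(W)\le J_n(W_0)$. By (P2) and the relation $f^*T^+=\la T^+$, we also have $m_{W_0}(f^{-n}(W\cap\Pi))\le\la^{-n}$.

Write $W(x)$ for the unstable plaque through $x\in\Pi$. Integrating over $W_0$, we get
\[
\int_{\Pi\cap f^{-n}\Pi}\cE(W(f^nx))\,d\mu(x)\le\mu(\Pi)\,\la^{-n}\int J_n\,d\nu^u\le\mu(\Pi)\,(Ct+o(1)).
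\]
By mixing, the left-hand side tends to $\mu(\Pi)^2\int\cE\,d\nu^u$.
\end{proof}

\begin{lemma}\label{L:BW}
There is a constant $C_1$ with the following property. Let $\psi$ be admissible, and let $a$ be a median of $\psi\circ\tilde\ell$ on $\Pi$. Then $\psi\circ\sigma_W\le a+C_1$ on $\D_{1/2}$, for all $W$ in a set of $\nu^u$-measure at least $9/10$.
\end{lemma}
\begin{proof}
Define $u$ as in Lemma~\ref{L:energy}. Let $\bar u_W$ and $\bar u_S$ be the Lebesgue means of $u\circ\sigma_W$ and $u\circ\sigma_S$ on $\D$. By \eqref{E:pot}, the measures $m_W$ have uniformly bounded energy. So they are uniformly bounded functionals on the Sobolev space $H^1(\D)$. With Poincar\'e's inequality, this gives
\[
\int|u\circ\sigma_W-\bar u_W|\,dm_W\le C\|\nabla(u\circ\sigma_W)\|_{L^2(\D)},
\]
and similarly for $S$.

By Lemma~\ref{L:energy}, both $\bar u_W$ and $\bar u_S$ are within $C\sqrt t$ of $u\circ\tilde\ell$ in $L^1(\nu^u\times\nu^s)$. The first depends only on $W$ and the second only on $S$. Hence all three functions are within $C\sqrt t$ of a constant. This constant is $O(\sqrt t)$, since $0$ is a median of $u\circ\tilde\ell$.

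By Markov's inequality, $\|u\circ\sigma_W\|_{H^1(\D)}\le C\sqrt t$ for $W$ in a set of measure at least $9/10$. For such a $W$, Fubini's theorem gives a circle centered at $0$, of radius between $1/2$ and $3/4$, on which the $H^1$ norm of $u\circ\sigma_W$ is at most $C\sqrt t$. The sup norm on this circle is then also at most $C\sqrt t$.

Fix $t$ so large that this last bound is less than $t$. Then $\psi\circ\sigma_W<a+t$ on the circle. Since $\psi\circ\sigma_W+C|z|^2$ is subharmonic, the maximum principle concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{TI:D}}
Let $V_N$ be the space of restrictions to $Z$ of sections of $H^N$, and put $D=\dim V_N$. We must show that $D=O(N^2)$. Let $\nu$ be the image of $\nu^u\times\nu^s$ under $\tilde\ell$. It does not charge proper subvarieties of $Z$.

\smallskip
\emph{Step 1: a balanced norm.} There is a Hermitian product on $V_N$ whose orthonormal bases $(P_i)$ satisfy
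\begin{equation}\label{E:bal}
\int\frac{P_i\overline{P_j}}{\sum_l|P_l|^2}\,d\nu=\frac{\delta_{ij}}D .
\end{equation}
This goes back to Bourguignon, Li and Yau \cite{BLY}; we recall the argument. Choose any basis, view $\nu$ as a measure on $\PP^{D-1}$, and consider the function
\[
g\longmapsto\int\log\frac{\|gv\|}{\|v\|}\,d\nu([v])
\]
on $\mathrm{SL}_D(\C)$. For some $\eta\in(0,1)$, the $\eta$-neighborhood of every hyperplane has mass at most $1/(2D)$. We have $\|gv\|\ge\eta\|g\|\|v\|$ outside one such neighborhood, and $\|gv\|\ge\|g\|^{1-D}\|v\|$ everywhere. So the function is at least $\log\eta+\frac12\log\|g\|$, and it has a minimum. The equation for a critical point is \eqref{E:bal}.

The function $\psi=\frac1{2N}\log\sum_i\|P_i\|^2$ is admissible, where $\|\cdot\|$ is the pointwise norm on $H^N$. Every unit vector $P\in V_N$ satisfies $\|P\|\le e^{N\psi}$ on $Z$. Let $a$ be a median of $\psi\circ\tilde\ell$ on $\Pi$. Call a stable or unstable plaque \emph{good} if it satisfies the conclusion of Lemma~\ref{L:BW}.

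\smallskip
\emph{Step 2: a well separated family of plaques.} Put $m=KN$, where the integer $K$ is chosen below. Pick good plaques $W_1,\dots,W_m\in\cU$ independently at random. For $S\in\cS$, let $w_i\in\D_{1/10}$ be the coordinate of $W_i\cap S$. By \eqref{E:pot} for $m_S$, the expectation of the non-negative quantity
\[
\Delta(S)=\sum_{i\ne j}\log\frac1{|w_i-w_j|}
\]
is at most $Cm^2$. So we can fix the $W_i$ in such a way that $\int\Delta\,d\nu^s\le Cm^2$. We can also ensure that $\sigma_{W_i}$ and $\sigma_S$ agree at $W_i\cap S$ for almost every $S$.

By Markov's inequality, there is a set $\cS'$ of good stable plaques, of measure at least $8/10$, with the following property. For $S\in\cS'$, at least $m/2$ indices $i$ satisfy
\begin{equation}\label{E:sep}
\sum_{j\ne i}\log\frac1{|w_i-w_j|}\le C_2m .
\end{equation}
The constant $C_2$ does not depend on $K$ or $N$.

\smallskip
\emph{Step 3: interpolation.} Let $K'$ be a second integer. Let $V'\subset V_N$ be the space of those $P$ such that each $P\circ\sigma_{W_i}$ vanishes at $0$ to order at least $K'N$. Its codimension is at most $KK'N^2$.

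Let $P\in V'$ be a unit vector. Trivialize the pull-back of $H$ to each plaque over $\D$, by a section whose norm lies between two fixed positive constants. On a good plaque, $P$ becomes a holomorphic function bounded on $\D_{1/2}$ by $M=e^{N(a+C_3)}$, where $C_3$ is a fixed constant. On $W_i$, the Schwarz lemma improves this bound to $5^{-K'N}M$ on $\D_{1/10}$.

Let $S\in\cS'$, and let $h$ be the function representing $P$ on $S$. After increasing $C_3$, we have $|h|\le M$ on $\D_{1/2}$ and $|h(w_i)|\le e^{C_3N}5^{-K'N}M$ for all $i$. Interpolate $h$ at the points $w_i$ that satisfy \eqref{E:sep}. The Lagrange basis polynomials are bounded by $e^{C_2m}$ on $\D_{1/10}$. In Hermite's remainder formula on the circle of radius $1/2$, each node contributes a factor at most $(1/5)/(2/5)=1/2$. Therefore, on $\D_{1/10}$,
\[
|h|\le M\Big(2\cdot2^{-m/2}+m\,e^{C_2m+C_3N}\,5^{-K'N}\Big).
\]
Choose first $K$ and then $K'$ large, independently of $N$. We obtain $\|P\circ\sigma_S\|\le e^{N(a-1)}$ on $\D_{1/10}$, for every $S\in\cS'$ and every unit vector $P\in V'$.

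\smallskip
\emph{Step 4: conclusion.} Choose the orthonormal basis $(P_i)$ so that its first $\dim V'$ elements span $V'$, and put
\[
\varrho=\sum_{i\le\dim V'}|P_i|^2\Big/\sum_{i\le D}|P_i|^2\ \le1 .
\]
The points of $\Pi$ that lie on a plaque of $\cS'$ and satisfy $\psi\circ\tilde\ell\ge a$ form a set of relative measure at least $3/10$. By Step~3, $\varrho\circ\tilde\ell\le De^{-2N}$ almost everywhere on this set. By \eqref{E:bal},
\[
1-\frac{KK'N^2}{D}\le\frac{\dim V'}D=\int\varrho\,d\nu\le\frac7{10}+De^{-2N}.
\]
Since $D$ grows at most polynomially in $N$, we get $D\le4KK'N^2$ for large $N$. Hence $\dim Z=2$. \qed

\subsection{Proof of Corollary~\ref{CI:E}}
If (1) holds, the linear stable foliation of the torus descends near a general point. This gives (2).

If (2) holds, the stable direction is holomorphic along the unstable manifold near each point of a set of positive measure. This property is invariant, so (3) follows by ergodicity.

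The stable direction is always holomorphic along stable manifolds, being their tangent line. If (3) holds, it is therefore rational by Theorem~\ref{TI:D}, and $f$ preserves a singular holomorphic foliation. By the theorem of Cantat and Favre \cite{CF} (see also \cite{CDp}), a surface automorphism of positive entropy that preserves such a foliation is a Kummer example. \qed

\subsection{Proof of Corollary~\ref{CI:F}}
By Theorems~\ref{TI:A} and~\ref{TI:D}, a measurable invariant line field of a rational cocycle with a single exponent is rational.

Let $A$ and $A'$ be rational cocycles with single exponents $\chi$ and $\chi'$. Suppose that $u:X\to\GL_r(\C)$ is measurable and $(u\circ f)A'=Au$. The cocycle $M\mapsto AMA'^{-1}$ on matrices has the single exponent $\chi-\chi'$. This number is zero, since by recurrence $\|u\|$ cannot grow or decay exponentially along almost every orbit. So the cocycle $(M,t)\mapsto(AMA'^{-1},t)$ has a single exponent. It preserves the line spanned by $(u,1)$, and hence $u$ is rational.

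For the additive equation, use the line spanned by $(u,1)$ and the unipotent cocycle $\left[\begin{smallmatrix}1&\varphi\\0&1\end{smallmatrix}\right]$. \qed

\section{Examples}\label{S:exam}

\subsection{A slow line that is not rational}
Take $f(z)=z^2$ on $\PP^1$, so that $\mu$ is the Lebesgue measure on the unit circle. Let $A=\left[\begin{smallmatrix}2&z\\0&1\end{smallmatrix}\right]$. The Weierstrass function
\[
u(z)=-\sum_{n\ge0}2^{-n-1}z^{2^n}
\]
satisfies $u(z^2)=2u(z)+z$. So the line spanned by $(u,1)$ is invariant and continuous on the circle. It is not rational, since the series is lacunary. Its exponent is $0$, and the other exponent is $\log2$. Thus the Oseledets filtration cannot be omitted from Theorem~\ref{TI:A}.

\subsection{One returning branch is not enough}
Let $f$ be an endomorphism of $\PP^2$ such that no iterate preserves a foliation or a web. Suppose that $f$ has a repelling fixed point at which it is conjugate to a diagonal linear map. The linearizing coordinates define two local foliations. Each is invariant under the inverse branch of $f^n$ that fixes the point. Neither is algebraic, since its Zariski closure would be a web invariant by $f$. So the condition $\limsup\mu(R_n)>0$ in Theorem~\ref{TI:C} cannot be replaced by $R_n\neq\emptyset$.

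\subsection{K3 and Enriques surfaces}
Kummer examples exist only on abelian surfaces, rational surfaces, and K3 surfaces of Picard number at least $17$; see \cite{CDp}. Let $f$ be an automorphism of positive entropy of an Enriques surface, or of a projective K3 surface of Picard number at most $16$. By Corollary~\ref{CI:E}, its stable direction is not tangent to a holomorphic foliation on any open set meeting the support of $\mu$. This direction is holomorphic along stable manifolds, but it is not rational. So both holomorphy assumptions in Theorem~\ref{TI:D} are needed.

\end{document}
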